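\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\epsilon}

\title[Spiralling global minimizers]{Spiralling global minimizers of the Bernoulli problem with an anisotropic $p$-Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that blow-ups of minimizers of a quasilinear Bernoulli problem need be neither homogeneous nor unique. For every $p>10/9$ and every sufficiently large dimension, we find real-analytic norms, arbitrarily close to the Euclidean one, whose $p$-Bernoulli functional has a global minimizer that rotates at constant speed under dilation. Hence no monotonicity formula forcing homogeneity can hold for these functionals. The same method gives a minimizer of an elliptic anisotropic perimeter in $\R^8$ none of whose blow-ups at its singular point is a cone.
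\end{abstract}

\keywords{Bernoulli problem, anisotropic $p$-Laplacian, global minimizers, blow-ups, anisotropic perimeter.}
\subjclass[2020]{35R35, 35J92, 35B44, 49Q20.}

\maketitle

\section{Introduction and main result}

This paper concerns the singularities of minimizers of
\begin{equation}\label{J}
J_H(v,D):=\int_D H(\nabla v)^p+(p-1)\lambda_+^p\chi_{\{v>0\}}+(p-1)\lambda_-^p\chi_{\{v<0\}}\,dx .
\end{equation}
Here $1<p<\infty$, and $H$ is a norm on $\R^n$, smooth away from the origin, with $H^2$ uniformly convex. We normalize $\lambda_+=1$ and allow any $\lambda_-\ge0$. The Euclidean norm gives the Bernoulli functional of the $p$-Laplacian. We use the following terminology.
\begin{itemize}
\item A \textit{global minimizer} is a function $u\in W^{1,p}_{\rm loc}(\R^n)$ that minimizes $J_H(\cdot,B)$ in $u+W^{1,p}_0(B)$ for every ball $B$.
\item The \textit{free boundary} of a nonnegative function $u$ is $F(u):=\partial\{u>0\}$.
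\item The \textit{blow-ups} of $u$ at the origin are the subsequential limits of $u(rx)/r$ as $r\to0$. The \textit{blow-downs} are the limits as $r\to\infty$.
\end{itemize}
With $\Phi:=H^p/p$, a nonnegative minimizer is a weak solution of
\begin{equation}\label{EL}
\begin{cases}
\dv D\Phi(\nabla u)=0 &\text{in }\{u>0\},\\
H(\nabla u)=1&\text{on }F(u).
\end{cases}
\end{equation}

For the Laplacian, the theory begun in \cite{AC,ACF} relies on monotonicity formulas. By the formula of Weiss \cite{W}, every blow-up is homogeneous of degree one, so the study of singularities reduces to the study of cones. This reduction underlies the determination of the critical dimension \cite{CJK,JS,DJ,O}, the uniqueness of blow-ups with an isolated singularity \cite{ESV}, and the regularity at two-phase points \cite{DSV}.

For $p\neq2$ no such formula is known, and the theory has had to work around its absence. Flat free boundaries are regular \cite{DP,BF1}, and exponents near $2$ can be treated by compactness \cite{P}. Bayrami and Fotouhi \cite{BF2} name the lack of monotonicity formulas as one of the main obstacles. They nevertheless prove that Lipschitz global solutions with an interior two-phase point are two-plane solutions, and in particular homogeneous. De Rosa, Neumayer and Yu \cite{DNY} have shown that the one-phase singular set has codimension greater than two, for the $p$-Laplacian and for uniformly convex integrands. They also show that monotonicity formulas of a specified local form fail for general integrands, in analogy with a theorem of Allard \cite{A} on anisotropic area.

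These results leave open whether the \textit{conclusion} of Weiss' theorem survives: are blow-ups of minimizers of an autonomous, scale-invariant problem always homogeneous? Singular minimizing cones for anisotropic area were found in \cite{M,MY}. In the examples of non-unique blow-ups in \cite{AK,BET}, which concern harmonic functions with rough free boundary data, each blow-up is still homogeneous. To our knowledge, no minimizer with a non-homogeneous blow-up was known, either for \eqref{J} or for anisotropic perimeters.

\subsection{Main results}
We answer the question in the negative. Norms are compared through their restrictions to the unit sphere, and a norm is called analytic if that restriction is real-analytic.

\begin{theorem}[Spiralling global minimizers]\label{T1}
Let $p>10/9$ and $n\ge n_0(p)$. Every $C^\infty$ neighborhood of the Euclidean norm on $\R^n$ contains an analytic norm $H$ for which $J_H$ has a nonnegative Lipschitz global minimizer $u$ with the following properties.
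\begin{enumerate}[label=(\roman*)]
\item In every ball, $u$ is the only minimizer with its boundary values. The origin belongs to $F(u)$, and $F(u)\setminus\{0\}$ is smooth.
\item There are a periodic one-parameter group of rotations $R_t$ and a number $\omega\ne0$ such that
\[
u(rx)/r=u(R_{-\omega\log r}\,x)\qquad\text{for all }r>0,\ x\in\R^n .
\]
\item The blow-ups of $u$ at the origin, and also its blow-downs, are exactly the functions $u\circ R_t$. They form a circle of distinct functions, and none of their positivity sets is a cone with vertex at the origin.
\end{enumerate}
\end{theorem}

The rescalings of $u$ are periodic in $\log r$, and a monotone periodic function is constant. This excludes Weiss-type formulas of every form, local or not.

\begin{corollary}
For $H$ as in Theorem \ref{T1}, there is no real-valued function $\mathcal W$ on the global minimizers $u$ with $0\in F(u)$ such that $r\mapsto\mathcal W(u(r\,\cdot)/r)$ is always monotone, and is constant only when $u$ is homogeneous.
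\end{corollary}

The method also applies to the geometric counterpart of \eqref{J}, the anisotropic perimeter $P_H(E,D)=\int_{D\cap\partial^*E}H(\nu_E)\,d\mathcal H^{n-1}$.

\begin{theorem}[Minimal boundaries without tangent cones]\label{T2}
Every $C^\infty$ neighborhood of the Euclidean norm on $\R^8$ contains an analytic norm $H$ for which there is a set $E$ with the following properties. It minimizes $P_H$ in every ball, $\partial E$ is smooth away from the origin, and $r^{-1}E=R_{\omega\log r}E$ for all $r>0$, with $R_t$ a periodic group of rotations. No blow-up of $E$ at the origin is a cone.
\end{theorem}

Dimension $8$ is optimal for norms near the Euclidean one, since in lower dimensions their minimizers are smooth \cite{SSA}.

Theorem \ref{T1} does not decide whether blow-ups are homogeneous for the Euclidean norm itself when $p\ne2$. It shows that a proof of this could not be stable under analytic perturbations of the norm. The condition $p>10/9$ is used only to prove minimality; the spiralling solutions of \eqref{EL} exist for all $p>1$. We make no attempt to optimize $n_0$.

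The idea is as follows. We start from an axially symmetric cone and perturb the norm so that it stays invariant under a group $R_t$ that moves the axis. The cone then persists as a solution whose axis turns with some speed $\omega$ in the variable $\log|x|$. A monotonicity formula would force $\omega=0$, and so would a reflection symmetry reversing $R_t$. We use rapidly oscillating perturbations with no such symmetry. For these, the second-order term of $\omega$ reduces to a local expression, which we show to be nonzero. Minimality then follows by sliding barriers, as in \cite{DJ}.

\subsection{Notation}
The following symbols keep their meaning throughout.
\begin{description}[style=nextline,leftmargin=2.7cm,font=\normalfont]
\item[$q,\ N$] the numbers $q=p-1$ and $N=n-2$
\item[$x',\ r,\ e_r$] $x'=(x_2,\dots,x_n)$; from Section 2 on, $r=|x'|$ and $e_r=(0,x'/r)$
\item[$z,\ \zeta$] the complex coordinates $z=x_1+ix_2$ and $\zeta=x_3+ix_4$; the corresponding components of a vector $\xi$ are $\xi_z$ and $\xi_\zeta$
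\item[$R_t$] the rotation $(z,\zeta)\mapsto(e^{it}z,e^{-it/m}\zeta)$ fixing $x_5,\dots,x_n$, where $m$ is a positive integer
\item[$\Phi_0$] the integrand $|\xi|^p/p$
\item[$\supp v$] the closure of $\{v\neq0\}$
\end{description}
The \textit{degree} of a function is its degree of positive homogeneity. If a vector field on a $k$-dimensional cone has degree $1-k$, then on the unit sphere its divergence equals the spherical divergence of its tangential part. We use this fact to integrate by parts on the sphere.

\subsection{Outline of the paper}
Section \ref{S2} describes the cone and its Jacobi fields. Section \ref{S3}, the core of the paper, produces the spiralling solutions. Barriers are built in Section \ref{S4}, and Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S5}. The Appendix contains a comparison lemma.

\section{An axially symmetric cone}\label{S2}

In this section $n$ is large, and the constants $c,C$, as well as those implicit in $\asymp$, depend only on $p$. Let $T(y)$ be the odd solution of
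\begin{equation}\label{ode}
T'=\frac{N(1-yT)}{d},\qquad T(0)=0,
\end{equation}
where
\begin{equation}\label{d}
d:=1+y^2+(q-1)\frac{(T+y)^2}{1+T^2}=q(1+y^2)-(q-1)\frac{(1-yT)^2}{1+T^2}.
\end{equation}
Put $b(y):=\exp\int_0^yNt\,d(t)^{-1}dt$ and $f:=b(1-yT)$. Then
\begin{equation}\label{f}
f'=-bT,\qquad f-yf'=b,\qquad f''=-Nb/d.
\end{equation}
The ratio $d/(1+y^2)$ lies between $1$ and $q$, and $T$ increases while $yT<1$. Hence $f$ has a first positive zero $y_0$. We have $T\le CNy$ on $[0,y_0]$ and $yT\le\frac12$ on $[0,y_0/2]$. Inserting these bounds in \eqref{ode} gives
\begin{equation}\label{sizes}
y_0\asymp N^{-1/2},\qquad T\asymp Ny\quad\text{and}\quad1\le b\le C\quad\text{on }[0,y_0].
\end{equation}
Set $c_0:=\big(b\sqrt{1+T^2}\big)^{-1}(y_0)\asymp N^{-1/2}$, $\cK:=\{|x_1|<y_0r\}$ and $S:=\cK\cap\partial B_1$. Define
\[
U(x)=U(x_1,r):=c_0\,r f(x_1/r)\quad\text{in }\cK,\qquad U:=0\quad\text{elsewhere}.
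\]
Note that $U_r=c_0b\ge c_0$ on $\overline{\cK}\setminus\{0\}$. The case $\rho(r)=r$ of the next lemma shows that $U$ solves \eqref{EL} for the Euclidean norm.

\begin{lemma}\label{Lrho}
Let $\rho(r)>0$ be smooth with $s:=\rho'>0$. Put $V(x)=U(x_1,\rho(r))$ and $y=x_1/\rho$. For $|y|\le y_0$ we have $|\nabla V|^2=c_0^2b^2(T^2+s^2)$ and
\begin{equation}\label{I}
\Delta_pV=\frac{Nc_0b}{\rho}|\nabla V|^{p-2}\,I,\qquad I:=\frac{\rho\rho'}{r}-\frac{d_s}{d}+\vartheta\,\frac{\rho\rho''}{N}.
\end{equation}
Here $\vartheta$ and $d_s(y)/(1+y^2s^2)$ lie between $1$ and $q$, we have $d_1=d$, and
\begin{equation}\label{ds}
s\,\partial_s\log d_s\le c_q+C|y|s,\qquad c_q:=\frac{2(1-\sqrt q)^+}{1+\sqrt q}.
\end{equation}
\end{lemma}

\begin{proof}
Assume $y\ge0$. By \eqref{f}, the gradient of $V$ in the $(x_1,r)$-plane is $c_0b(-T,s)$, and its Hessian in that plane is
\[
c_0\rho^{-1}f''\,(1,-ys)\otimes(1,-ys)+c_0b\rho''\,e_r\otimes e_r .
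\]
The other $N$ eigenvalues of $D^2V$ equal $c_0bs/r$. This gives \eqref{I} with
\[
d_s=(1+y^2s^2)\big(1+(q-1)\cos^2(\varphi-\arctan ys)\big),\qquad\varphi=\arctan(s/T).
\]
Since $s\partial_s\varphi=\sin\varphi\cos\varphi$, we get
\[
s\,\partial_s\log d_s=\frac{2(1-q)}{\cos^{-2}\varphi+q\sin^{-2}\varphi}+O(ys).
\]
The denominator is at least $(1+\sqrt q)^2$.
\end{proof}

\subsection{Jacobi fields}
Let $A:=D^2\Phi_0(\nabla U)$, and define
\[
Lv:=\dv(A\nabla v)\quad\text{in }\cK,\qquad \mathcal Bv:=\nabla U\cdot\nabla(v/U_r)\quad\text{on }\partial\cK\setminus\{0\}.
\]
A \textit{Jacobi field} is a solution of $Lv=0$, $\mathcal Bv=0$. As we shall see in Lemma \ref{Lift}, this is the linearization of \eqref{EL} at $U$. In particular,
\[
\phi:=x_1\partial_2U-x_2\partial_1U=x_2U_r\,(y+T),\qquad y=x_1/r,
\]
is a Jacobi field of degree one.

The vector field $A^{-1}x/(x\cdot A^{-1}x)$ is axially symmetric, has degree $-1$, and its scalar product with $x$ is $1$. It is therefore the sum of $\nabla\log r$ and the gradient of an even function of $y$. Write it as $\nabla\log\varrho$, where $\varrho>0$ has degree one. Then
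\begin{equation}\label{varrho}
A\nabla\log\varrho=\mathfrak c\,x,\qquad \mathfrak c=\frac{q|\nabla U|^{p-2}}{r^2d}.
\end{equation}
It follows that $\nabla U\cdot\nabla\varrho=0$ on $\partial\cK$ and that, for $G$ of degree zero,
\begin{equation}\label{sep}
L(\varrho^\lambda G)=\varrho^\lambda\big(LG+\lambda(\lambda+N)\mathfrak c\,G\big).
\end{equation}
Take $G=\phi/\varrho$. Comparing $\lambda=1$ with $\lambda=1-n$, and differentiating at $\lambda=1$, we find that
\begin{equation}\label{psi}
\psi:=\varrho^{-n}\phi\ \text{ is a Jacobi field},\qquad L(\phi\log\varrho)=n\mathfrak c\,\phi .
\end{equation}

Let $\Gamma$ be the group generated by the three sign changes of $z$, of $\zeta$, and of $(x_5,\dots,x_n)$.

\begin{lemma}\label{Lker}
If $n$ is large, every $\Gamma$-invariant Jacobi field of degree one is a multiple of $\phi$.
\end{lemma}

\begin{proof}
Expand the field in terms $\varrho\,U_r\,h(y)Y_j(x'/r)$, with $Y_j$ a spherical harmonic of order $j$. Since $L(U_rx_2/r)=L\partial_2U=0$, there is a function $d^*(y)$ such that
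\[
L(U_rhY_j)=r^{-2}|\nabla U|^{p-2}U_rY_j\big(dh''+d^*h'-(j-1)(j+N)h\big).
\]
For $j=0$ and $h=T$ this vanishes, because $U_rT=-\partial_1U$. On the other hand $(bdT')'=Nf'=-NbT$, so $d^*=(bd)'/b$. By \eqref{sep}, each term of our Jacobi field satisfies
\begin{equation}\label{SL}
(bdh')'=b\cV_jh,\qquad h'(y_0)=0,\qquad \cV_j:=(j-1)(j+N)-(N+1)q/d .
\end{equation}
Since $-I\in\Gamma$, the function $h$ has the parity of $j$.

\textbf{Case (i): $j=0$.} The even solutions of the equation are the multiples of $U/(\varrho U_r)$, because $LU=0$. This function has nonzero derivative at $y_0$, so $h=0$.

\textbf{Case (ii): $j$ odd.} The field $\phi$ gives a solution of \eqref{SL} for $j=1$ that is positive on $(0,y_0]$. Thus zero is the lowest odd eigenvalue for $j=1$. As $\cV_j>\cV_1$ for $j\ge3$, the only solutions correspond to combinations of $x_iU_r(y+T)$, $i\ge2$. Invariance under $z\mapsto-z$ leaves only $i=2$.

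\textbf{Case (iii): $j\ge2$ even.} We have $\int_0^{y_0}b(dh'^2+\cV_jh^2)=0$. If $q\le1$, then $d\ge q$ and $\cV_j\ge1$, so $h=0$. If $q>1$, then \eqref{d} and \eqref{sizes} give
\[
-\frac{CN}{1+N^2y^2}\le\cV_2\le C\quad\text{on }[0,y_0],\qquad \cV_2\le-cN\quad\text{on }[0,c/N].
\]
In particular $\int_0^{y_0}|\cV_2|\le C$. For $j\ge4$ we use $\cV_j\ge\cV_2+2N$ and the inequality $\sup h^2\le CN^{-1/2}\int_0^{y_0}(h'^2+Nh^2)$ to get $h=0$. For $j=2$, suppose that $h(0)=1$. The equation gives $|h'|\le C\sup|h|$, hence $|h-1|\le Cy_0$. But then $0=\int_0^{y_0}b\cV_2h\le Cy_0-c<0$.
\end{proof}

\section{Spiralling solutions}\label{S3}

Fix $p>1$ and $n$ as in Lemma \ref{Lker}; constants may now depend on $n$. A function $\Psi\in C^\infty(\R^n\setminus\{0\})$ is \textit{$m$-admissible} if it has degree $p$ and is invariant under $\Gamma$ and under all $R_t$. For small $\ep$, the integrand $\Phi=\Phi_0+\ep\Psi$ equals $H^p/p$ for a norm $H$ of the kind allowed in \eqref{J}.

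Extend $\varrho$ to a smooth positive function of degree one on $\R^n\setminus\{0\}$. Using a fixed bounded linear operator, extend each $h\in C^{8,\alpha}(\overline S)$ to a function of degree one that vanishes near the $x_1$-axis. Define
\begin{equation}\label{Xi}
\Xi(x):=R_{\omega\log\varrho(x)}\big(x+h(x)e_r\big),\qquad u:=U\circ\Xi^{-1}.
\end{equation}
For small $(h,\omega)$, the map $\Xi$ is a proper local diffeomorphism of $\R^n\setminus\{0\}$, hence a diffeomorphism. We set $\Xi(0)=0$. Since $\Xi(e^tx)=e^tR_{\omega t}\Xi(x)$, the function $u$ is Lipschitz and satisfies
\begin{equation}\label{spiral}
u(e^tR_{\omega t}x)=e^tu(x).
\end{equation}

\begin{proposition}[Existence of spirals]\label{Pspiral}
There are an integer $m$, an analytic $m$-admissible $\Psi$, and a smooth curve $(h_\ep,\omega_\ep)$ vanishing at $\ep=0$, such that $u$ in \eqref{Xi} solves \eqref{EL} classically away from the origin for $\Phi=\Phi_0+\ep\Psi$, and $\omega_\ep\ne0$ for all small $\ep\neq0$.
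\end{proposition}

\subsection{Persistence of the cone}

\begin{lemma}\label{Lift}
For every $m$-admissible $\Psi$ there is a smooth curve $(h_\ep,\omega_\ep)$, vanishing at $\ep=0$, for which $u$ solves \eqref{EL} away from the origin. The derivatives $\omega'_0$ and $\omega''_0$ of $\omega_\ep$ at $\ep=0$ depend continuously on $\Psi\in C^\infty(\partial B_1)$.
\end{lemma}

\begin{proof}
By \eqref{spiral} and the invariance of $\Phi$, it suffices to solve
\[
\mathcal F(h,\omega,\ep):=\Big(\big(\dv D\Phi(\nabla u)\big)\circ\Xi\big|_S,\ \big(H(\nabla u)-1\big)\circ\Xi\big|_{\partial S}\Big)=0 .
\]
We regard $\mathcal F$ as a smooth map into $C^{6,\alpha}(\overline S)\times C^{7,\alpha}(\partial S)$, and work with $\Gamma$-invariant functions only. Using $\nabla u\circ\Xi=D\Xi^{-T}\nabla U$, the identity $\nabla U\cdot\nabla\varrho=0$ on $\partial S$, and \eqref{psi}, we find that the differential in $(h,\omega)$ at the origin is
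\[
(h,\omega)\mapsto-\big(L(U_rh)+n\omega\,\mathfrak c\,\phi,\ \mathcal B(U_rh)\big).
\]
The part acting on $h$ is a uniformly elliptic Neumann problem on $S$, so it has index zero. By Lemma \ref{Lker} its kernel is spanned by $\phi/U_r$. The pair $(\mathfrak c\phi,0)$ is not in its range: Green's formula gives $\int_S\psi Lv=0$ whenever $v$ has degree one and $\mathcal Bv=0$, whereas $\int_S\mathfrak c\,\phi\,\psi>0$. So the differential is an isomorphism once we require $\int_Sh\phi/U_r=0$, and the implicit function theorem applies. The last assertion follows by differentiating $\mathcal F=0$ twice in $\ep$.
\end{proof}

\subsection{Oscillating perturbations}
Write $\xi''=(\xi_3,\dots,\xi_n)$ and $P=\xi_z/|\xi''|\in\mathbb C\simeq\R^2$. Fix smooth functions $\chi_1,\chi_2\ge0$, positive exactly on $(\frac12,2)$ and on $(\frac14,\frac34)$ respectively. Fix also $g_0$ such that, near $[\frac12,2]$,
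\begin{equation}\label{g0}
g_0'(s)>0,\qquad g_0'(s)^2+s^{-2}=9-(s-1)^2 .
\end{equation}
For a small $\kappa>0$ put
\begin{gather*}
\chi(\xi):=|\xi''|^p\,\chi_1(|P|/\kappa)\,\chi_2(|\xi_\zeta|/|\xi''|),\\
g(\xi):=\arg P+g_0(|P|/\kappa),\qquad\Theta(\xi):=m\arg\xi_\zeta+g(\xi).
\end{gather*}
The function $\chi(\nabla U)$ vanishes near $\partial S$, because $|P|\ge T(y_0)$ on $\nabla U(\partial S)$. For every even integer $\ell>0$, the function
\[
\Psi_\ell:=\ell^{-1}\chi\cos(\ell\Theta)
\]
is $m$-admissible. Let $U_t:=U+t\psi$. For an expression $Y[u]$ in the derivatives of $u$, we write $\delta Y:=\partial_tY[U_t]|_{t=0}$.

\begin{lemma}\label{Lwkb}
If $\omega_0'=\omega_0''=0$ for every $\Psi_\ell$, then
\begin{equation}\label{star}
\int_S\delta\left[\frac{\chi(\nabla u)^2\,\big(D\Theta(\nabla u)\cdot\nabla\theta\big)^2}{D^2\Phi_0(\nabla u)[\nabla\theta,\nabla\theta]}\right]=0,\qquad\text{where }\theta=\Theta(\nabla u).
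\end{equation}
\end{lemma}

\begin{proof}
All derivatives in $t$ are taken at $t=0$, and constants are independent of $\ell$.

\textbf{Step 1. The second-order condition.}
By the assumption, the solution given by Lemma \ref{Lift} expands as $U+\ep v+\ep^2v_2+o(\ep^2)$, where $v$ and $v_2$ have degree one. They satisfy
\begin{gather*}
Lv=-\dv D\Psi_\ell(\nabla U),\\
Lv_2=-\dv\Big(D^2\Psi_\ell(\nabla U)\nabla v+\tfrac12D^3\Phi_0(\nabla U)[\nabla v,\nabla v]\Big).
\end{gather*}
Since $\Psi_\ell$ vanishes near $\nabla U(\partial S)$, on $\partial S$ we have $\mathcal Bv=0$ and $|\mathcal Bv_2|\le C(|v|+|\nabla v|+|D^2v|)^2$. Define
\[
e(u,v):=\tfrac12D^2\Phi_0(\nabla u)[\nabla v,\nabla v]+D\Psi_\ell(\nabla u)\cdot\nabla v .
\]
Multiply the equation for $v_2$ by the Jacobi field $\psi$, which has degree $1-n$, and integrate by parts on $S$. We obtain
\begin{equation}\label{solv}
\Big|\int_S\partial_t\,e(U_t,v)\Big|\le C\sup_{\partial S}\big(|v|+|\nabla v|+|D^2v|\big)^2 .
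\end{equation}

\textbf{Step 2. Approximation of $v$.}
Let $\theta_t=\Theta(\nabla U_t)$. Its derivative with respect to $\arg\zeta$ equals $m$, so $\nabla\theta_0\neq0$. The equation for $v$ has the form $Lv=\operatorname{Re}\big(e^{i\ell\theta_0}(\ell f_1+f_0+\ell^{-1}f_{-1})\big)$, with $f_1=\chi\,D\Theta\cdot\nabla\theta_0$. Moreover,
\[
L(\alpha e^{i\ell\theta_0})=e^{i\ell\theta_0}\big(-\ell^2A[\nabla\theta_0,\nabla\theta_0]\alpha+i\ell(2A\nabla\theta_0\cdot\nabla\alpha+\alpha L\theta_0)+L\alpha\big).
\]
Matching powers of $\ell$ therefore determines, one after the other, amplitudes $\alpha_1,\dots,\alpha_6$ of degree one. They are supported in $\supp\chi(\nabla U)$, are $\Gamma$-invariant, and do not depend on $\arg\zeta$ or $\ell$. The first is
\begin{equation}\label{a1}
\alpha_1=-\frac{\chi\,D\Theta\cdot\nabla\theta_0}{A[\nabla\theta_0,\nabla\theta_0]}.
\end{equation}
Set $\tilde v_t:=\operatorname{Re}\big(e^{i\ell\theta_t}\sum_{j=1}^6\ell^{-j}\alpha_j\big)$. Then $\|L(v-\tilde v_0)\|_{C^{1}(\overline S)}\le C\ell^{-2}$. Both $v/U_r$ and $\tilde v_0/U_r$ are orthogonal to $\phi/U_r$, the latter because it has mean zero in $\arg\zeta$. Schauder estimates and Lemma \ref{Lker} give $\|v-\tilde v_0\|_{C^2(\overline S)}\le C\ell^{-2}$. Since $|D^2\Psi_\ell(\nabla U)|\le C\ell$ and $|\nabla\tilde v_0|\le C$, and $\tilde v_0$ vanishes near $\partial S$, it follows from \eqref{solv} that $\int_S\partial_te(U_t,\tilde v_0)\to0$ as $\ell\to\infty$.

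\textbf{Step 3. Averaging.}
The function $\partial_t\tilde v_t$ has degree $1-n$, and on $S$ it is bounded and compactly supported. Hence
\[
\int_S\partial_te(U,\tilde v_t)=\int_S\big(A\nabla\tilde v_0+D\Psi_\ell(\nabla U)\big)\cdot\nabla\partial_t\tilde v_t=\int_SL(v-\tilde v_0)\,\partial_t\tilde v_t\longrightarrow0 .
\]
With Step 2 this gives $\int_S\partial_te(U_t,\tilde v_t)\to0$. Now
\[
e(U_t,\tilde v_t)=e_0+\operatorname{Re}\big(e_2\,e^{2i\ell\theta_t}\big),
\]
where $e_0$ and $e_2$ are polynomials in $1/\ell$ whose coefficients are smooth in $(x,t)$ and independent of $\arg\zeta$. The second term integrates to zero in $\arg\zeta$. The constant coefficient of $e_0$ is
\[
\tfrac14\alpha_1^2\,D^2\Phi_0(\nabla U_t)[\nabla\theta_t,\nabla\theta_t]+\tfrac12\alpha_1\,\chi(\nabla U_t)\,D\Theta(\nabla U_t)\cdot\nabla\theta_t .
\]
By \eqref{a1}, this expression is minimal with respect to $\alpha_1$ when $t=0$. Its $t$-derivative is thus the $t$-derivative of its minimum value, and that value is $-\frac14$ times the bracket in \eqref{star}.
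\end{proof}

\subsection{Proof of Proposition \ref{Pspiral}}
It suffices to show that, for some $\kappa$ and $m$, identity \eqref{star} fails. Indeed, some $\Psi_\ell$ then has $(\omega_0',\omega_0'')\ne(0,0)$. Approximate it on the sphere by polynomials, and average these over the compact group generated by $\Gamma$ and $R_t$. By Lemma \ref{Lift} we obtain an analytic $\Psi$ with the same property. So fix a small $\kappa$ and suppose that \eqref{star} holds for all $m$.

\medskip
\textbf{Step 1. Expansion in $m$.}
Let $\sigma=|x''|$. The functions $u=U_t$ depend only on $(z,\sigma)$, and $u_\sigma>0$ in the relevant region. Thus $\theta=m\arg\zeta+G$, where $G=g(\nabla u)$ depends only on $(z,\sigma)$. Put $\nu=\nabla u/|\nabla u|$, $a=I+(q-1)\nu\otimes\nu$, and
\begin{gather*}
X:=\sigma u_\sigma\,Dg(\nabla u)\cdot\nabla G,\qquad Y:=\sigma^2a[\nabla G,\nabla G],\\
W:=\chi_1(|P|/\kappa)^2u_\sigma^{2p-2}|\nabla u|^{2-p},\qquad Z:=m^2\sigma^2/|\zeta|^2,
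\end{gather*}
with $P=\nabla_zu/u_\sigma$. The bracket in \eqref{star} equals
\[
\chi_2(|\zeta|/\sigma)^2\,W\,\frac{(Z+X)^2}{Z+Y}=\chi_2(|\zeta|/\sigma)^2\,W\Big(Z+2X-Y+\frac{(X-Y)^2}{Z+Y}\Big).
\]
For large $m$ the left side of \eqref{star} is therefore a convergent Laurent series in $m^{-2}$, with a simple pole at most, and all its coefficients must vanish. In each coefficient, integration over $x''/\sigma\in\mathbb S^{n-3}$ contributes a positive factor. With $\widetilde W:=W(X-Y)^2$ we conclude that
\begin{equation}\label{moments}
0=\int_S\delta\big(\widetilde WY^j\big)=\int_SY^{j-1}\big(j\,\widetilde W\,\delta Y+Y\,\delta\widetilde W\big)\qquad\text{for all }j\ge1 .
\end{equation}
From now on $X$, $Y$ and $W$ are evaluated at $U$. Let $\mathcal M$ be the set where $Y$ attains its maximum over $S\cap\supp W$. We shall prove that
\begin{equation}\label{goal}
\widetilde W>0\quad\text{and}\quad\delta Y>0\qquad\text{on }\mathcal M .
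\end{equation}
This contradicts \eqref{moments}. Indeed, for large $j$ the last bracket in \eqref{moments} is at least $cj$ on a fixed neighborhood of $\mathcal M$, and the contribution of the complement is exponentially smaller.

\medskip
\textbf{Step 2. Location of the maximum.}
By homogeneity we may compute on $\{\sigma=1\}$, where $|z|\asymp\kappa$ on $\supp W$. Since $f(y)=1-Ny^2/2+O(y^4)$,
\begin{equation}\label{taylor}
P=(-Nx_1,x_2)+O(|z|^3),\qquad \phi/U_\sigma=(N+1)x_1x_2+O(|z|^4).
\end{equation}
Write $z=\kappa\tau$ and $\hat P=(-N\tau_1,\tau_2)$. Let $k=(k_1,k_2)$ be the gradient of $\arg(\cdot)+g_0(|\cdot|)$ evaluated at $\hat P$. As $\kappa\to0$ we have, uniformly in $\tau$,
\[
\kappa\nabla_zG\to(-Nk_1,k_2),\qquad\kappa^2Y\to N^2k_1^2+k_2^2,\qquad\kappa^2X\to-Nk_1^2+k_2^2 .
\]
By \eqref{g0}, the limit of $\kappa^2Y$ is maximal exactly where $|\hat P|=1$ and $k_2=g_0'(1)\hat P_2+\hat P_1=0$. At these two points
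\begin{equation}\label{maxpt}
k_2=0,\qquad k_1\ne0,\qquad\nabla_\tau k_1=0,\qquad\tau_1\tau_2>0,
\end{equation}
where the third relation expresses criticality. The set $\mathcal M$ accumulates only at these points as $\kappa\to0$. Hence, for small $\kappa$, we have $\widetilde W>0$ and $\nabla Y=0$ on $\mathcal M$.

\medskip
\textbf{Step 3. The sign of $\delta Y$.}
Let $\bar x$ be a maximum point and $\eta=\varrho^{-n}$. Split $\psi=\eta(\bar x)\phi+\tilde\psi$, where $\tilde\psi=(\eta-\eta(\bar x))\phi$. The expression $Y[u]$ commutes with rotations of $z$. Its variation in the direction $\phi$ is therefore $x_1\partial_2Y-x_2\partial_1Y$, which vanishes at $\bar x$. So we may compute $\delta Y(\bar x)$ with $\tilde\psi$ in place of $\psi$.

The corresponding variation of $G$ is $(\eta-\eta(\bar x))G^*+\Pi$, where $G^*$ is smooth and
\[
\Pi=\frac{\phi}{U_\sigma}\,D_Pg\cdot(\nabla_z\eta-P\,\partial_\sigma\eta).
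\]
By \eqref{varrho}, the vector $a\nabla\eta$ is parallel to $x$. Since $G$ has degree zero, $a[\nabla G,\nabla\eta]=0$. Thus, at $\bar x$,
\[
\delta Y=2a[\nabla G,\nabla\Pi]+2(q-1)(\nu\cdot\nabla G)(\delta\nu\cdot\nabla G).
\]
Here $\nu_z=O(\kappa)$, $\partial_\sigma G=O(1)$ and $\nu\cdot\nabla G=O(1)$. Also $\delta\nu=O(\kappa^2)$, because $\nabla\tilde\psi(\bar x)=\phi\nabla\eta$. So the last term is $O(\kappa)$.

It remains to evaluate $\Pi$. We have $\nabla\log\varrho=(1+O(|z|^2))\big(qx-(q-1)(x\cdot\nu)\nu\big)$ and $\nu_z-P\nu_\sigma=0$. Hence
\[
\nabla_z\eta-P\partial_\sigma\eta=-nq\,\eta_0\,(z-P)+O(|z|^3),
\]
where $\eta_0>0$ is the value of $\eta$ at $z=0$. By \eqref{taylor},
\[
\kappa^{-2}\Pi\longrightarrow-nq\,\eta_0(N+1)^2\,k_1\tau_1^2\tau_2\qquad\text{in }C^1\text{ with respect to }\tau .
\]
By homogeneity, $\partial_\sigma\Pi=O(\kappa^2)$. Using \eqref{maxpt}, we arrive at
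\[
\delta Y(\bar x)=2\nabla_zG\cdot\nabla_z\Pi+o(1)=4nq\,\eta_0N(N+1)^2\,k_1^2\,\tau_1\tau_2+o(1).
\]
This is positive for small $\kappa$, which proves \eqref{goal} and the proposition. \qed

\section{Barriers}\label{S4}

\begin{definition}
A function $Q$ of class $C^2$ near $x_0$, with $Q(x_0)\ge0$ and $\nabla Q(x_0)\ne0$, is a strict subsolution at $x_0$ if $D^2\Phi(\nabla Q):D^2Q>0$ at $x_0$ and, in case $Q(x_0)=0$, also $H(\nabla Q(x_0))>1$. Strict supersolutions are defined by reversing these two inequalities. We also call $Q$ a strict supersolution at $x_0$ if $Q(x_0)>0$, $\nabla Q(x_0)=0$ and $D^2\Phi(e):D^2Q(x_0)<0$ for all unit vectors $e$.
\end{definition}

\begin{proposition}\label{Pbar}
Let $p>10/9$, let $n$ be large, and let $u$ be the solution of Proposition \ref{Pspiral} with $\ep$ small. There are continuous functions $V^\pm\ge0$ on $\R^n$, with $V^\pm-u$ bounded, such that:
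\begin{enumerate}[label=(\roman*)]
\item $V^+>u$ on $\supp u$, and near each point of $\supp V^+$ the function $V^+$ is the positive part of a strict supersolution;
\item $V^-=0$ near the origin, $V^-<u$ on $\supp V^-$, and at each point of $\supp V^-$ a strict subsolution touches $V^-$ from below.
\end{enumerate}
\end{proposition}

The construction is guided by the principle that an elliptic equation in high dimension behaves like a parabolic one with time $-r^2/2n$; see \cite{Dy}. From this viewpoint $U$ corresponds to a self-similar extinction profile, as in \cite{CV}, and the barriers are changes of time.

\begin{proof}
In Steps 1 and 2 we take $\ep=0$, and constants depend only on $p$.

\textbf{Step 1. Changing the radial variable.}
The condition $p>10/9$ means precisely that $c_q<1$. Fix $\beta\in(c_q,1)$ and an even integer $M\ge4$ with $\gamma:=\frac{M-2}{M-1}>\beta$. For $\rho=\rho_\pm:=(r^M\pm1)^{1/M}$ we have
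\[
s=(r/\rho)^{M-1},\qquad\rho\rho'/r=s^\gamma,\qquad\rho\rho''=(M-1)(s^\gamma-s^2).
\]
Given $s_0>1$, inequality \eqref{ds} shows that $s^{-\beta}d_s$ decreases on $(0,s_0]$ when $n$ is large. On that interval $|s^\gamma-s^2|\le C(s_0)|s^\gamma-s^\beta|$. So, for $n$ large depending on $s_0$,
\begin{equation}\label{signs}
I\le\tfrac12(s^\gamma-s^\beta)<0\ \text{ if }0<s<1,\qquad I\ge\tfrac12(s^\gamma-s^\beta)>0\ \text{ if }1<s\le s_0 .
\end{equation}
On the free boundary, $|\nabla V|^2-1=c_0^2b^2(s^2-1)$. Therefore $V_0^+:=U(x_1,\rho_+)$ satisfies (i). This includes the axis $r=0$, where $D^2V_0^+$ is a negative multiple of $e_1\otimes e_1$. Likewise $V_1:=U(x_1,\rho_-)$ is a strict subsolution on its support in $\{r\ge r_1\}$, for any fixed $r_1>1$ and $n$ large.

\textbf{Step 2. Closing the subsolution.}
Let $\Lambda,K\ge1$ and $0<\delta\le\frac14$ be constants to be fixed in this order. For $1-\delta<r\le r_2:=1+\delta$ put
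\[
\rho_2:=\Lambda^{1/2}\big(r^2-(1-\delta)^2\big)^{1/2},\qquad\rho_*:=\frac{2\Lambda}{\sqrt N},\qquad V_2:=K\big(U(x_1,\rho_2)-c_0\rho_*\big)^+,
\]
and let $V_2=0$ for $r\le1-\delta$. Here $s=\Lambda r/\rho_2$ and $\rho_2\rho_2''=\Lambda-s^2$. Since $f\le1$, on $\supp V_2$ we have $\rho_2\ge\rho_*$, so $s^2\le N$. Then \eqref{I} and \eqref{sizes} give $I\ge\Lambda-C$, and we fix $\Lambda$ so that $I>0$.

On the free boundary of $V_2$ we have $\rho_2f(y)=\rho_*$. If $|y|\ge y_0/2$, then $|T|\ge c\sqrt N$. Otherwise $f\ge\frac12$, so $\rho_2\le2\rho_*$ and $s\ge c\sqrt N$. In both cases $|\nabla V_2|\ge cK$, and we fix $K$ so that $cK>1$.

Since $\rho_2(r_2)=2\sqrt{\Lambda\delta}$ and $\rho_-(r_2)\ge\delta^{1/M}$, we can fix $\delta$ so that $K\rho_2(r_2)<\min\{\rho_-(r_2),\frac12\}$. As $KU(x_1,\rho)\le U(x_1,K\rho)$, we get $V_2<U$ on $\supp V_2$, and $V_2<V_1$ on $\supp V_2\cap\{r=r_2\}$. Finally, fix $r_1\in(1,r_2)$ with $\rho_-(r_1)\le\frac12\rho_2(r_1)$. For large $n$ we have $\rho_*<\frac12\rho_2(r_1)$, and $U_r\ge c_0$ gives $V_2>V_1$ on $\supp V_1\cap\{r=r_1\}$. Consequently (ii) holds for
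\[
V_0^-:=\begin{cases}V_2,&r\le r_1,\\ \max\{V_1,V_2\},&r_1\le r\le r_2,\\ V_1,&r\ge r_2.\end{cases}
\]

\textbf{Step 3. Perturbation.}
Now fix $n$. Using a cutoff function, replace $\Xi$ by a diffeomorphism $\widetilde\Xi$ of $\R^n$ that equals $\Xi$ outside $B_{1/2}$ and the identity in $B_{1/4}$. Set $V^\pm:=V_0^\pm\circ\widetilde\Xi^{-1}$. As $\ep\to0$, the map $\widetilde\Xi$ tends to the identity in $C^3_{\rm loc}$, and $\Xi$ tends to it uniformly on bounded sets. So for small $\ep$ the strict differential inequalities persist on any given bounded set. The ordering with respect to $u$ persists near the origin for the same reason, and elsewhere because all three functions are composed with the same map.

It remains to check the differential inequalities for large $r$. By the scaling property of $\Xi$, it suffices to consider $U^\mu:=U(x_1,(r^M+\mu)^{1/M})$ at points with $r=1$, for small $\mu\in\R$. Parametrize these points as $x=(y(1+\mu)^{1/M},e)$, with $|y|\le y_0$ and $|e|=1$. Let $E_\ep(\mu,y,e)$ denote either of the quantities
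\[
\dv D\Phi\big(\nabla(U^\mu\circ\Xi^{-1})\big),\qquad H\big(\nabla(U^\mu\circ\Xi^{-1})\big)-1,
\]
evaluated at $\Xi(x)$, the second only for $y=\pm y_0$. Then $E_\ep=0$ at $\mu=0$, because $u$ is a solution. Moreover $E_\ep\to E_0$ in $C^1$, and $\partial_\mu E_0<0$ at $\mu=0$ by Step 1. Hence there is $\mu_0>0$, independent of small $\ep$, such that $\mu E_\ep<0$ for $0<|\mu|\le\mu_0$. These are the required signs.
\end{proof}

\section{Proofs of the main theorems}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u$ be given by Proposition \ref{Pspiral}, with $\ep\ne0$ small. Its free boundary is smooth away from the origin by elliptic regularity, and (ii) is \eqref{spiral}. For small $\ep$ we have $u(e_1)=0<u(e_2)$, while $e_2=R_{\pi/2}e_1$. So $\{u>0\}$ is not invariant under $R_t$. Since $\omega\ne0$, it is not invariant under dilations either, and (iii) follows.

To prove minimality, fix a ball $B$. By the direct method there is a minimizer $w$ of $J_H(\cdot,B)$ in $u+W^{1,p}_0(B)$. Comparison with $w^+$ shows that $w\ge0$. The function $w$ is continuous in $\overline B$, since the integrand has $p$-growth and the datum is Lipschitz \cite[Chapter 7]{G}. Extend it by $u$ outside $B$. We show that $w=u$, using the functions
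\[
V_t^\pm(x):=e^tV^\pm(e^{-t}R_{-\omega t}x).
\]
By \eqref{spiral} and the invariance of $H$, they have all the properties listed in Proposition \ref{Pbar}. They converge uniformly to $u$ as $t\to-\infty$.

For large $t$, the support of $V_t^-$ misses $\overline B$. Suppose that, as $t$ decreases, the inequality $V_t^-<w$ on $\overline B\cap\supp V_t^-$ fails for a first time. Then $V_t^-\le w$, with equality at some $x_0\in\overline B\cap\supp V_t^-$. Since $V_t^-<u$ on its support, $x_0\in B$. This contradicts Lemma \ref{Lcomp}(i). Hence $w\ge u$.

Since $V^+(0)>0$, we have $V^+_t>w$ on $\overline B$ for large $t$. Suppose that this inequality fails on $\overline B\cap\supp w$ for a first time. Then $V_t^+\ge w$, with equality at some $x_0\in\overline B\cap\supp w$. We have $x_0\in\supp V_t^+$, because $V^+_{t'}(x_0)>0$ for $t'>t$. Lemma \ref{Lcomp}(ii) gives a function $0\le\tilde w\le w$ of smaller energy that differs from $w$ only near $x_0$. It is a competitor even if $x_0\in\partial B$: in that case $x_0\notin\supp u$, so $w$ vanishes outside $B$ near $x_0$. This contradiction shows that $w\le u$.
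\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We follow Section \ref{S3} with $p=1$ and the Simons cone in place of $U$. Split $x\in\R^8$ into $x^+=(x_1,x_3,x_4,x_5)$ and $x^-=(x_2,x_6,x_7,x_8)$, and let $\mathsf J$ be the reflection $(x^+,x^-)\mapsto(x^+,-x^-)$. Put
\[
\mathcal C:=\{|x^+|=|x^-|>0\},\qquad S:=\mathcal C\cap\partial B_1,\qquad\nu:=\mathsf Jx/|x|,\qquad\sigma:=|(x_3,x_4,x_5)| .
\]
The group $\Gamma$ is now generated by the sign changes of $z$, of $(x_3,x_4,x_5)$ and of $(x_6,x_7,x_8)$. We take $H=|\xi|+\ep\Psi$, where $\Psi$ is $m$-admissible of degree one.

\textbf{Step 1. Persistence.}
The Jacobi operator of $\mathcal C$ is $L=\Delta_{\mathcal C}+6|x|^{-2}$. Jacobi fields of degree one correspond to the eigenvalue $12$ of $-\Delta_S$. The eigenvalues of $-\Delta_S$ are $2i(i+2)+2j(j+2)$, so $i=j=1$. Up to multiples, the only $\Gamma$-invariant such field is
\[
\phi:=\Omega x\cdot\nu=-2x_1x_2/|x|,\qquad\text{where }\Omega x=(-x_2,x_1,0,\dots,0).
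\]
Moreover $\psi:=|x|^{-7}\phi$ is a Jacobi field, and $L(\phi\log|x|)=7|x|^{-2}\phi$. The proof of Lemma \ref{Lift}, now without boundary, gives $(h_\ep,\omega_\ep)$ such that the image of $\mathcal C$ under
\[
\Xi(x):=R_{\omega\log|x|}\big(x+h(x)\nu(x)\big)
\]
has zero anisotropic mean curvature. As before, $h$ is extended with degree one, so that $\Xi$ is a diffeomorphism of $\R^8\setminus\{0\}$.

\textbf{Step 2. The moment identities.}
Suppose that $\omega_0'=\omega_0''=0$ for all $m$ and $\Psi$. We use $\Psi_\ell=\ell^{-1}\chi\cos(\ell\Theta)$ with
\[
\Theta=m\arg\xi_\zeta+g,\qquad g=\arg\xi_z+g_0,\qquad\chi=|\xi|\,\chi_1\,\chi_2(|\xi_\zeta|/\sigma(\xi)),
\]
where $g_0$ and $\chi_1\geq0$ are functions of $|\xi_z|/|\xi|$ and $\sigma(\xi)/|\xi|$, chosen in Step 3.

For a function $h$ on $\mathcal C$, let $\mathbf n[h]$ be the normal to $x\mapsto x+h\nu$ whose length is the area element. It is a smooth function of $(x,h,\nabla h)$, affine in $\nabla h$, and the anisotropic area has density $H(\mathbf n[h])$. Test the Euler--Lagrange equation with $\psi$ on $S$ and expand to second order in $\ep$. This gives \eqref{solv} with right-hand side zero, with $t\psi$ in place of $U_t$, with $v=\partial_\ep h_\ep|_{\ep=0}$, and with
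\[
e(h,v)=\Big(\tfrac12\partial_s^2\big|\mathbf n[h+sv]\big|+\partial_s\Psi_\ell(\mathbf n[h+sv])\Big)\Big|_{s=0}.
\]
Steps 2 and 3 of Lemma \ref{Lwkb} apply to this $e$. The only new terms contain $\tilde v_t$ undifferentiated, so they carry a factor $1/\ell$ and do not enter the constant coefficient of $e_0$. We obtain
\[
\int_S\delta\Big[\,|\mathbf n|\,\chi(\nu)^2\,\frac{(D\Theta(\nu)\cdot\nabla\theta)^2}{|\nabla\theta|^2}\Big]=0,\qquad\theta=\Theta(\nu).
\]
Here $\nu$ and $\nabla$ are the unit normal and the tangential gradient of the normal graph of $t\psi$, and $\delta$ is the derivative at $t=0$. Expanding in $m$ as before yields \eqref{moments}, now with $G=g(\nu)$ and
\[
X=\sigma\nu_\sigma\,Dg(\nu)\cdot\nabla G,\qquad Y=\sigma^2|\nabla G|^2,\qquad W=|\mathbf n|\,\chi_1^2\,\nu_\sigma^{-2}.
\]

\textbf{Step 3. The rotation speed is not zero.}
On $S$ we have $\sigma^2=\frac12-x_1^2$ and $G=-\arg z+G_0(x_1^2,x_2^2)$. Both $G_0$ and $\chi_1$ can be prescribed as arbitrary smooth functions of $(x_1^2,x_2^2)$ near $(\frac14,\frac14)$. Also
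\[
Y=\big(\tfrac12-x_1^2\big)\big((1-2x_1^2)(\partial_1G)^2+(1-2x_2^2)(\partial_2G)^2\big).
\]
Near $z_0=(\frac12,\frac12)$, choose $G$ with $(\partial_1G,\partial_2G)(z_0)=(3,-1)$ and $Y=\frac54-|z-z_0|^2$. This is an eikonal equation, solvable locally by characteristics. At $\bar z_0=(\frac12,-\frac12)$ we then have $(\partial_1G,\partial_2G)=(1,-1)$ and $Y=\frac14$. If $\chi_1$ has small support and is positive at $z_0$, the maximum set $\mathcal M$ is $\{z=\pm z_0\}$. We verify \eqref{goal} there.

The vector $\nabla G$ is tangent to $S$ and equals $\mathsf J$ applied to the part of $Dg$ tangent to $S$. Let $\nabla^-G$ be its $x^-$-component, which is nonzero on $\mathcal M$. Then $X-Y=-2\sigma^2|\nabla^-G|^2$, so $\widetilde W>0$ on $\mathcal M$.

The variation of $Y$ in the direction $\phi$ is a tangential derivative of $Y$, which vanishes on $\mathcal M$. So we may replace $\psi$ by $(|x|^{-7}-1)\phi$. This function vanishes on $S$. Along $S$ it therefore changes neither $\sigma$ nor the metric, and $\delta\nu=7\phi x$. Hence
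\[
\delta Y=14\sigma^2\,\nabla G\cdot\nabla(\phi\,Dg\cdot x).
\]
Let $\mathbf t:=\Omega x-\phi\nu$, which is tangent to $S$. From $Dg\cdot\Omega\nu=1$ and $\Omega\nu=-\mathsf J\mathbf t-\phi x$ we get $\phi\,Dg\cdot x=-1-\mathbf t\cdot\nabla G$. Thus
\[
\delta Y=-14\sigma^2\Big(\tfrac12\mathbf t\cdot\nabla|\nabla G|^2-\phi\,\mathsf J\nabla G\cdot\nabla G\Big).
\]
On $\mathcal M$, the relations $\nabla Y=0$ and $\mathbf t\cdot\nabla\log\sigma=-\phi$ give $\frac12\mathbf t\cdot\nabla|\nabla G|^2=\phi|\nabla G|^2$. As $\phi=-\frac12$ there,
\[
\delta Y=-28\,\sigma^2\phi\,|\nabla^-G|^2>0 .
\]
This contradicts \eqref{moments}. Approximating by polynomials, we obtain an integer $m$ and an analytic $\Psi$ with $\omega_\ep\ne0$ for small $\ep\ne0$.

\textbf{Step 4. Minimality.}
We use a sub-calibration as in \cite{DPP}, with the exponent $7/2$ that appears in \cite{Da}. Let $\varphi_0=|x^+|^{7/2}-|x^-|^{7/2}$, a function of class $C^3$. At points with $|x^\pm|=e^{\pm t}$,
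\[
|\nabla\varphi_0|^3\dv\frac{\nabla\varphi_0}{|\nabla\varphi_0|}=\Big(\frac72\Big)^3\Big(6\sinh\frac{13t}2-11\sinh\frac{7t}2\Big).
\]
Since $6\cdot13>11\cdot7$, this has the sign of $t$ and positive derivative at $t=0$. Where $x^\mp=0$, the divergence equals $\pm3/|x|$. Hence $\varphi_0^{-1}\dv(\nabla\varphi_0/|\nabla\varphi_0|)\ge c>0$ on $\partial B_1\setminus S$.

Put $\varphi=\varphi_0\circ\Xi^{-1}$, $\mathbf X=DH(\nabla\varphi)$ and $E=\{\varphi<0\}$. The function $(\dv\mathbf X)\circ\Xi$ has degree $-1$ and vanishes on $\mathcal C$ by Step 1. As $\ep\to0$ it converges in $C^1(\partial B_1)$ to $\dv(\nabla\varphi_0/|\nabla\varphi_0|)$. So for small $\ep$, $\dv\mathbf X$ has the sign of $\varphi$. The field $\mathbf X$ is bounded, and $\mathbf X\cdot e\le H(e)$ for all $e$, with equality for $e=\nu_E$ on $\partial E$. If $E'$ has locally finite perimeter and $E'\triangle E\Subset B$, the divergence theorem gives
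\[
P_H(E',B)-P_H(E,B)\ge\int(\chi_{E'}-\chi_E)\dv\mathbf X\ge0 .
\]
Finally, $\Xi(e^tx)=e^tR_{\omega t}\Xi(x)$ gives the stated scaling of $E$. Since $e_2\in E$ and $e_1\notin\overline E$, none of the sets $R_tE$ is a cone.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}

The following comparison lemma is the variational form of the viscosity conditions for \eqref{EL}; compare \cite[Lemma 3.1]{BF1}. We include a proof because the norm is not Euclidean.

\begin{lemma}\label{Lcomp}
Let $w\ge0$ be continuous and of class $W^{1,p}$ near $x_0$, and let $Q(x_0)=w(x_0)$. In each of the following cases, the energy of $w$ can be strictly decreased by a change in an arbitrarily small neighborhood of $x_0$.
\begin{enumerate}[label=(\roman*)]
\item $Q$ is a strict subsolution at $x_0$, and $Q\le w$ near $x_0$.
\item $Q$ is a strict supersolution at $x_0\in\supp w$, and $Q^+\ge w$ near $x_0$. In this case the new function $\tilde w$ satisfies $0\le\tilde w\le w$.
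\end{enumerate}
\end{lemma}

\begin{proof}
We use the convexity of $\Phi$ and the identity $D\Phi(\xi)\cdot\xi=H(\xi)^p$. Let $0<\delta'\ll\delta\ll1$.

(i) Put $\tilde Q=Q-\delta|x-x_0|^2+\delta'$ and $\tilde w=\max\{w,\tilde Q\}$. The set $O=\{\tilde Q>w\}$ is open, nonempty and close to $x_0$. By convexity,
\begin{multline*}
J_H(w,O)-J_H(\tilde w,O)\\
\ge p\int_OD\Phi(\nabla\tilde Q)\cdot\nabla(w-\tilde Q)+(p-1)\int_{O\cap\{w=0\}}\big(H(\nabla\tilde Q)^p-1\big).
\end{multline*}
The first integral equals $\int_O(\tilde Q-w)\dv D\Phi(\nabla\tilde Q)>0$. The second is nonnegative, and its domain is empty if $w(x_0)>0$.

(ii) Put $\tilde Q=Q+\delta|x-x_0|^2-\delta'$ and $\tilde w=\min\{w,\tilde Q^+\}$. The set $O=\{w>\tilde Q^+\}$ is close to $x_0$, and it is nonempty because $x_0\in\supp w$. Now
\begin{multline*}
J_H(w,O)-J_H(\tilde w,O)\\
\ge p\int_OD\Phi(\nabla\tilde Q)\cdot\nabla(w-\tilde Q^+)+(p-1)\int_{O\cap\{\tilde Q\le0\}}\big(1-H(\nabla\tilde Q)^p\big),
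\end{multline*}
which is positive in the same way. If $\nabla Q(x_0)=0$, choose $\delta$ so that $D^2\tilde Q(x_0)$ is invertible. Then $D\Phi(\nabla\tilde Q)$ is continuous, and it is $C^1$ with negative divergence in a punctured neighborhood of $x_0$. So the integration by parts remains valid.
\end{proof}

\end{document}
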